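\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\check{D}}
\newcommand{\oT}{\overline{T}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oO}{\overline{O}}
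\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}

\title{Prescribing Frobenius on Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a dimension and a degree. We show that, in all large characteristics, every admissible $F$-zip whose codimension is smaller than the number of moduli is the primitive de Rham cohomology of a smooth hypersurface. We deduce a geometric converse to Mazur's inequality for Newton polygons in an explicit range. The result on $F$-zips holds for any smooth projective family with full symplectic or orthogonal monodromy. It requires neither a Shimura variety nor any knowledge of the singular members of the family.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Applications}

Frobenius endows a smooth projective variety in characteristic $p$ with discrete invariants which vary in families. The best known is the Newton polygon, which lies on or above the Hodge polygon by Mazur's theorem \cite{Maz73}. Its mod $p$ companion is the $F$-zip of Moonen and Wedhorn \cite{MW04}, which refines the Hasse--Witt matrix and extends the Ekedahl--Oort type to higher weight. The possible values of these invariants are classified by linear algebra. This paper is about which values are attained by hypersurfaces.

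\begin{definition}
An \textbf{$F$-zip} over an $\IF_p$-scheme is a vector bundle $H$ with a decreasing filtration $\Fil^\bullet$, an increasing filtration $C_\bullet$, and isomorphisms $\varphi_i:F^*\gr^i_{\Fil}H\to\gr_i^CH$. It is \textbf{polarized of weight $r$} if it has a perfect $(-1)^r$-symmetric pairing which identifies it with the Tate twist $H^\vee(-r)$. A \textbf{type} is an isomorphism class of polarized $F$-zips over $\overline{\IF}_p$. Its \textbf{codimension} is its codimension in the moduli stack of polarized $F$-zips with the same Hodge numbers.
\end{definition}

We always take $p$ odd. The stack is then smooth of dimension $0$ and has finitely many points. When $r$ is even, $\varphi$ acts on an orientation of $H$ by a sign, which is constant in connected families. We call a type \emph{admissible} for a family if it has the Hodge numbers of the family and, for $r$ even, the same sign.

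Fix $r\ge2$ and $d\ge3$ with $(r,d)\ne(2,3)$. Hypersurfaces of degree $d$ in $\mathbb{P}^{r+1}$ have
\[
n(r,d)=\binom{d+r+1}{d}-(r+2)^2
\]
moduli. By the type, Hodge polygon or Newton polygon of a hypersurface we mean that of its primitive middle cohomology.

\begin{question}\label{ques}
Which types, and which Newton polygons, occur for smooth hypersurfaces of dimension $r$ and degree $d$ over $\overline{\IF}_p$?
\end{question}

A dimension count predicts a positive-dimensional family for each admissible type of codimension less than $n(r,d)$. We confirm this for large $p$.

\begin{theorem}\label{thm:types}
There exists $p_0=p_0(r,d)$ such that the following holds for $p>p_0$. Every admissible type $\tau$ of codimension $c<n(r,d)$ is the type of a smooth hypersurface over $\overline{\IF}_p$, and the locus of such hypersurfaces has a component of codimension $c$. If $c=n(r,d)$, then some smooth hypersurface has type in the closure of $\tau$.
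\end{theorem}

Now let $\mu$ be the Hodge polygon, viewed as a convex function on $[0,h]$, where $h$ is the primitive Betti number. Let $\nu\ge\mu$ be a convex polygon with the same endpoints and with vertices in $\IZ^2$. Call $\nu$ \emph{symmetric} if the slopes $\lambda$ and $r-\lambda$ always have equal multiplicity, and set
\[
a(\nu)=\int_0^h(\nu-\mu)+(\nu-\mu)(h/2).
\]

\begin{theorem}\label{thm:newton}
Let $\nu$ be symmetric with $a(\nu)<n(r,d)$. If $r$ is even, assume that $r/2$ is a slope of $\nu$. Then for every $p>p_0(r,d)$, the polygon $\nu$ is the Newton polygon of a smooth hypersurface over $\overline{\IF}_p$.
\end{theorem}

\noindent For quintic surfaces, for instance, $n(2,5)=40$, and the polygon with slopes $\frac12,1,\frac32$ of multiplicities $8,36,8$ has $a(\nu)=16$.

Both results come from a theorem on arbitrary families. Let $L\subset\IC$ be a number field and $R=\cO_L[1/N]$. Let $T$ be a smooth $R$-scheme with geometrically connected fibres, and let $X\to T$ be smooth and projective of relative dimension $r$. Write $G$ for the symplectic or special orthogonal group of the primitive middle cohomology. We say that the family has \emph{big monodromy} if $G$ is almost simple and is the identity component of the algebraic monodromy group of $X_\IC\to T_\IC$.

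\begin{theorem}\label{thm:main}
Suppose that $X\to T$ has big monodromy, and let $n$ be the generic rank of its period map. Then for all large $p$, all maps $R\to k=\overline{\IF}_p$, and all admissible types $\tau$ of codimension $c$:
\begin{itemize}
\item[(a)] if $c\le n$, some point of $T(k)$ has type in the closure of $\tau$;
\item[(b)] if $c<n$, the locus of type $\tau$ in $T_k$ is non-empty and has a component of codimension $c$.
\end{itemize}
\end{theorem}

\noindent Since $T$ may be replaced by any dense open subscheme, these loci become Zariski dense in $T$ as $p$ varies.

\begin{remark}
We do not answer Question \ref{ques} in full. We give no explicit value for $p_0$, and we do not treat types of codimension greater than $n(r,d)$, which a dimension count predicts to be absent. Also, the expected codimension of a Newton stratum can be as small as about $a(\nu)/2$. So the range in Theorem \ref{thm:newton}, unlike that in Theorem \ref{thm:types}, can fall short of the prediction by a factor of about two.
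\end{remark}

\subsection{Earlier Work}

To place these statements, we recall what is known in neighbouring situations.
\begin{itemize}
\item[(i)] For abstract $F$-crystals, the converse to Mazur's inequality is a theorem of Kottwitz and Rapoport \cite{KR03}. It does not produce varieties.
\item[(ii)] The general hypersurface is ordinary in every characteristic, by Illusie \cite{Ill90a}, following work of Koblitz \cite{Kob75} on the Hasse--Witt matrix. This is the case $c=0$. Fermat hypersurfaces give other types, but these are dictated by the class of $p$ modulo $d$.
\item[(iii)] On many Shimura varieties the strata are known to be non-empty; see \cite{VW13}, and \cite{EvdG15} for K3 surfaces. For most $(r,d)$, however, the period domain is not Hermitian, and there is no such ambient variety.
\item[(iv)] In the opposite direction, Ogus \cite{Ogu01} used the Gauss--Manin connection to bound the vanishing order of Hasse invariants. Urbanik \cite{Urb23} combined jets with the Ax--Schanuel theorem to bound the dimensions of special loci uniformly in $p$. Urbanik and Yang \cite{UY26} applied this to subvarieties of the flag variety defined by Frobenius, and obtained non-density results for supersingular loci.
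\item[(v)] Over $\IC$, Hodge loci of non-negative expected dimension do exist under a monodromy hypothesis \cite{ES22,KU25}. The proofs move a subdomain by rational points of $G$, an operation which is not available for a Frobenius stratum.
\end{itemize}

\subsection{Proof Strategy}

After slicing we may assume $\dim T=c$. We compactify $T$ and pass to the space $Y$ of flags refining the Hodge filtration, as in \cite{EvdG15,GK19}. There the stratum becomes a degeneracy locus of expected dimension zero. For a suitable choice of this locus, its degree has order $p^{m}$, where $m=\dim Y$. The difficulty is that the locus usually has components of excess dimension in the boundary, and these might account for the whole degree.

We show that if the locus lay inside a fixed divisor, its degree would be $O(p^{m-1})$. In outline this resembles Hrushovski's twisted Lang--Weil estimate \cite{Hru04}, but here the Frobenius structure changes with $p$ and has unbounded degree. What makes the estimate possible is a \L ojasiewicz inequality whose exponent is independent of $p$ (Proposition \ref{prop:loj}). If it failed, an ultraproduct of arcs would yield a horizontal flag in characteristic zero in a position forbidden by Ax--Schanuel. The flag which defines the degeneracy locus need not be horizontal along such arcs. We replace it by one which is, using projections in the building of $G$.

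\subsection{Notations and conventions}

Throughout, $k=\overline{\IF}_p$ is equipped with a map $R\to k$. We enlarge $L$ and $N$ freely. Constants, including those implied by $O(\cdot)$, do not depend on $p$ or on $R\to k$. A \emph{flag} is a Borel subgroup of $G$, or equivalently the chain of isotropic subspaces which it stabilizes. It \emph{refines} a filtration if it stabilizes that filtration.

\section{$F$-zips and Flags}

\subsection{Relative Position}

We take $G$ split over $\IZ[1/2]$. Let $\cB=G/B$ be its flag variety, $b=\dim\cB$, and $W$ its Weyl group. For $w\in W$ let $O_w=G\cdot(B,wB)\subset\cB\times\cB$, with closure $\oO_w$. For flags over a field, put $\dist(E,E')=\ell(w)$ if $(E,E')\in O_w$. This is the gallery distance in the building of $G$. We use the same notation for flags in a $G$-bundle.

Let $\cD$ be the variety of self-dual filtrations with the given Hodge numbers. If $r$ is even, big monodromy and Griffiths transversality force the middle Hodge number to be non-zero. Thus $\cD$ is homogeneous under $G$. The following is the gate property of buildings \cite[\S5.3]{AB08}.

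\begin{lemma}\label{lem:gate}
Let $\Fil\in\cD$ and $U\in\cB$ be defined over a field of characteristic zero. There is a unique flag $\pr(U)$ refining $\Fil$ such that
\[
\dist(U,E)=\dist(U,\pr(U))+\dist(\pr(U),E)
\]
for all flags $E$ refining $\Fil$ over any extension field. It is defined over the given field, and $\dist(U,\pr(U))$ is the dimension of the $U$-orbit of $\Fil$ in $\cD$.
\end{lemma}

\subsection{Types as Degeneracy Conditions}

Let $H$ be a polarized $F$-zip over a connected base, oriented if $r$ is even. A flag $E$ refining $\Fil$ amounts to a flag in $\gr_{\Fil}H$. Pull it back by Frobenius and transport it by $\varphi$. The result is a flag $\Phi E$ refining $C$. This construction commutes with base change and has two further properties, both immediate.
\begin{itemize}
\item[($\Phi$1)] For each $v$ in the Weyl group of the Levi quotient attached to $\Fil$, there is $v^\dagger\in W$ of the same length with the following property. If $E,E'$ are flags refining $\Fil$, over any base, and $(E,E')$ factors through $\oO_v$, then $(\Phi E,\Phi E')$ factors through $\oO_{v^\dagger}$.
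\item[($\Phi$2)] Suppose that $H$ has a connection for which $C$ and $\varphi$ are horizontal, where $F^*\gr_{\Fil}H$ carries its canonical connection. Then $\Phi E$ is horizontal for every $E$.
\end{itemize}

If $G$ is an even orthogonal group, let $w\mapsto w'$ be the automorphism of $W$ given by reversing the orientation. Otherwise put $w'=w$. We identify $\cD$ with the variety of increasing filtrations by setting $C_i=\Fil^{r-i}$.

\begin{proposition}[Pink--Wedhorn--Ziegler]\label{prop:pwz}
For each admissible type $\tau$ of codimension $c$ there is $w\in W$ such that:
\begin{itemize}
\item[(a)] $\ell(w)=\dim\cD-c$, and the Schubert variety $\overline{BwB}/B$ maps birationally onto its image in $\cD$;
\item[(b)] an admissible $F$-zip over an algebraically closed field lies in the closure of $\tau$ if and only if it has a flag $E$ refining $\Fil$ with $(E,\Phi E)\in\oO_w\cup\oO_{w'}$.
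\end{itemize}
\end{proposition}

\begin{proof}
Oriented admissible $F$-zips are classified by the orbits on $G$ of the zip group $\mathcal{E}$ of an orbitally finite zip datum $(G,P,Q,\varphi)$; see \cite{MW04,PWZ15}. Let $(B,T_0,g)$ be a frame and $J$ the type of $Q$. We use the dual parametrization of \cite[\S11]{PWZ11}. It says that the orbits are the sets $\mathcal{E}\cdot gBwB$ with $w$ of minimal length in $wW_J$, and that such an orbit has dimension $\dim P+\ell(w)$. This gives (a).

The stabilizer in $\mathcal{E}$ of the standard flag has projective quotient, so the closure of the orbit is $\mathcal{E}\cdot g\overline{BwB}$. This is the set of $F$-zips having a flag with $(E,\Phi E)\in\oO_w$. Forgetting the orientation identifies $w$ with $w'$, which gives (b).
\end{proof}

\subsection{Extension to the Boundary}

\begin{setup}\label{setup}
Let $\oT$ be smooth and projective over $R$, with geometrically connected fibres of dimension $n\ge1$. Let $T\subset\oT$ be the complement of a relative normal crossings divisor. Let $(\oH,\Fil,\nabla)$ be a filtered $G$-bundle on $\oT$ with logarithmic connection. We assume:
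\begin{itemize}
\item[(i)] over $\IC$, it is the canonical extension of a polarized $\IZ$-variation of Hodge structure with unipotent local monodromy, big monodromy and generically finite period map;
\item[(ii)] over each $k$, it underlies a polarized $F$-zip on $\oT_k$ whose $C$ and $\varphi$ are horizontal on $T_k$.
\end{itemize}
\end{setup}

\begin{lemma}\label{lem:extend}
Consider a family with big monodromy and generically finite period map. After a dominant generically finite base change, its primitive de Rham cohomology agrees, on a dense open subscheme and compatibly with the $F$-zip structures, with a bundle as in Setup \ref{setup}.
\end{lemma}

\begin{proof}
After a finite \'etale cover the monodromy lies in $G$. Compactify the family and apply semistable reduction \cite{ALT18}. After an alteration of the base and a modification of the total space, we obtain a morphism $f:\overline{X}\to\oT$ of smooth projective varieties which is locally a product of maps $(x_1,\dots,x_j)\mapsto x_1\cdots x_j$ and a smooth map.

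For such $f$ the logarithmic Hodge and de Rham cohomology sheaves are locally free, and the Hodge spectral sequence degenerates. Moreover the local monodromy is unipotent, and de Rham cohomology is the canonical extension \cite{Ill90b,IKN05}. Spread this out over $R$. Over $k$, the logarithmic Cartier isomorphism \cite{Ill90b} identifies the $E_2$-terms of the conjugate spectral sequence with Frobenius pullbacks of the Hodge bundles. That spectral sequence degenerates by a count of ranks. We obtain an $F$-zip on $\oT_k$, and its $C$ and $\varphi$ are horizontal on $T_k$ \cite[\S\S2--3]{Kat72}.

The generic fibre of $f$ maps birationally onto that of the original family. So the original primitive cohomology is the image of a flat orthogonal projector, built from pullback, its adjoint, and the hyperplane class. The projector, the perfect pairing and the orientation extend to the canonical extension and spread out over $R$. Over $k$ the projector and the pairing respect the $F$-zip structure on a dense open set, hence everywhere. Let $\oH$ be the image of the projector.
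\end{proof}

We work in Setup \ref{setup} until \S\ref{sec:conclusion}.

\section{Consequences of Ax--Schanuel}

Let $\psi:S\to\cD_\IC$ be a local period map on a ball $S\subset T(\IC)$, and let $Z\subset\cD_\IC$ be an irreducible closed subvariety. The theorem of Bakker and Tsimerman \cite[Thm.~1.1]{BT19} implies that any component of $\psi^{-1}(Z)$ of dimension greater than $n-\operatorname{codim}Z$ lies in a proper weak Mumford--Tate subvariety of $T_\IC$. If such a subvariety contains a Hodge-generic point, it is defined by a normal subgroup of the generic Mumford--Tate group. As $G$ is almost simple, the period map is then constant on it.

\subsection{The Atypical Locus}

The next statement is a case of the jet construction of \cite{Urb23} and \cite[\S3.1]{UY26}. We include the proof in the form we need.

\begin{proposition}\label{prop:atyp}
There is a proper closed subset $\Sigma\subset T_L$ with the following property. Let $(K,\partial)$ be a differential field with $L$ among its constants. Let $t\in(T_L\smallsetminus\Sigma)(K)$ satisfy $\partial t\ne0$, and let $U$ be a horizontal flag in $t^*\oH$. Then the $U$-orbit of $t^*\Fil$ has dimension greater than $\dim\cD-n$.
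\end{proposition}

\begin{proof}
For $q\ge1$, consider triples $(t,U,Z)$, where $t$ is a geometric point of $T_L$, $U$ is a flag in $\oH_t$, and $Z$ is a Schubert variety for $U$ of codimension at least $n$. Call the triple \emph{$q$-good} if there is a $q$-jet of a curve at $t$, with non-zero tangent vector, along which $\Fil$ stays in $Z$ in the horizontal trivialization. This condition is constructible and defined over $L$. Let $\Sigma_q\subset T_L$ be the image of the $q$-good triples.

Suppose that every $\Sigma_q$ is dense. Then there is a Hodge-generic $t\in T(\IC)$ which lies in every $\Sigma_q$ and at which the period map is immersive. The $q$-good triples above $t$ form a decreasing sequence of non-empty constructible sets. They have a common point $(t,U,Z)$, because $\IC$ is uncountable. The germ of $\psi^{-1}(Z)$ at $t$ then contains immersed jets of every order, so it has positive dimension. This contradicts the preceding discussion. Hence some $\Sigma_q$ is not dense, and we let $\Sigma$ be its closure.

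Given $(K,\partial,t,U)$, apply the Taylor homomorphism $K\to K[[z]]$, $a\mapsto\sum_j\partial^ja\,z^j/j!$. We get a formal arc at $t$ with tangent vector $\partial t$, along which $\Fil$ stays in the orbit closure for the parallel transport of $U$. If this orbit had codimension at least $n$, then $t$ would lie in $\Sigma$.
\end{proof}

\subsection{Positivity of Schubert Classes}

\begin{proposition}\label{prop:pos}
Let $Q$ be a homogeneous polynomial of degree $n$ in the Chern classes of the pieces of a graded bundle. Suppose that on $\cD$ the class $(-1)^nQ(\gr_{\Fil})$ is that of a non-empty sum $Z$ of Schubert varieties. Then $\int_{\oT}Q(\gr_{\Fil}\oH)>0$.
\end{proposition}

\begin{proof}
Let $\alpha$ be the Chern--Weil form of $Q$ on $T(\IC)$ for the Hodge metrics. Since the local monodromy is unipotent, the intersection number equals $\int_{T(\IC)}\alpha$; see \cite[\S5]{CKS86} and \cite[\S5]{Kol87}.

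Let $\psi:S\to\cD$ be a local period map, $t\in S$ and $x=\psi(t)$. Let $K_x\subset G(\IC)$ be the compact form preserving the Hodge metric at $x$. This metric induces $K_x$-invariant metrics on the graded pieces over $\cD$. Let $\beta_x$ be the resulting Chern--Weil form of $(-1)^nQ$. In a horizontal direction $\xi$ at $x$, the curvature of the Hodge metric on a vector $e$ is $|\xi e|^2-|\xi^*e|^2$ \cite{Gri70}, and that of the $K_x$-invariant metric is its negative. Hence $\alpha_t=(\psi^*\beta_x)_t$.

The translates $Z_U$ of $Z$ are indexed by $U\in\cB(\IC)$. Let $\omega_x$ be the average of the currents $[Z_U]$ for the $K_x$-invariant probability measure. It is a smooth invariant form in the class of $\beta_x$, so $\beta_x-\omega_x=d\eta$ with $\eta$ invariant of odd degree. The Weil operator acts on $\cD$ through $K_x$, fixes $x$, and is $-1$ on the horizontal tangent space. So $\eta$ vanishes on the horizontal distribution, at $x$ and therefore everywhere (cf.\ \cite{Rob16}). Thus $\psi^*\eta=0$ and
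\[
\alpha_t=(\psi^*\omega_{\psi(t)})_t .
\]

The measure $\psi^*\omega_x$ is the average of the counting measures of the sets $\psi^{-1}(Z_U)$, so $\alpha\ge0$. Now centre $S$ at a point $t_0\notin\Sigma$, and put $x_0=\psi(t_0)$. For $S$ small, the measures on $\cB(\IC)$ attached to the points $x\in\psi(S)$ are uniformly comparable. So $\alpha\ge\epsilon\,\psi^*\omega_{x_0}$ on $S$ for some $\epsilon>0$.

Choose $U$ with $x_0\in Z_U$. Proposition \ref{prop:atyp}, applied to the field of meromorphic germs in one variable, shows that $t_0$ is isolated in $\psi^{-1}(Z_U)$. An isolated intersection in complementary dimensions persists under small translations. So $\psi^{-1}(Z_{U'})\neq\varnothing$ for all $U'$ near $U$, and $\psi^*\omega_{x_0}$ has positive mass.
\end{proof}

\section{A Uniform \L ojasiewicz Inequality}

Fix an ample effective relative divisor $\Theta\subset\oT$ which contains $\oT\smallsetminus T$ and $\Sigma$. In this section $w\in W$ is any element with
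\[
\ell(w)\le\dim\cD-n .
\]
An \emph{arc} is a $k$-morphism $\gamma:\Spec k[[s]]\to\oT_k$ which does not factor through $\Theta$. Let $V$ be the valuation ring of an algebraic closure of $k((s))$, with $\ord(s)=1$.

\begin{definition}
We attach three numbers to an arc $\gamma$.
\begin{itemize}
\item[-] $e(\gamma)$ is the order of $\gamma^*\Theta$.
\item[-] $\iota(\gamma)\in[1,\infty]$ is the minimum of $\ord\big(s\frac{d}{ds}\gamma^*u\big)$, for $u$ in a system of \'etale coordinates at $\gamma(0)$. Equivalently, it is the least exponent prime to $p$ which occurs in $\gamma$.
\item[-] $\delta(\gamma)\in[0,\infty]$ is the supremum of the rational $a\ge0$ for which there is a flag $E$ over $V$, refining $\gamma^*\Fil$, such that $(E,\Phi E)$ factors through $\oO_w$ modulo $s^a$.
\end{itemize}
\end{definition}

The flags refining $\gamma^*\Fil$ form a split flag variety over $k[[s]]$. It is covered by affine spaces, so flags modulo $s^a$ can be lifted. Consequently
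\begin{equation}\label{eq:cong}
\gamma\equiv\gamma'\bmod s^a\quad\Longrightarrow\quad\min(\delta(\gamma),a)=\min(\delta(\gamma'),a).
\end{equation}
Substituting $s^p$ for $s$ multiplies both $e$ and $\delta$ by $p$.

\subsection{The Differential Estimate}

\begin{proposition}\label{prop:diff}
There is an integer $c_0\geq 1$ such that $\delta(\gamma)\le c_0\,(e(\gamma)+\iota(\gamma))$ for all large $p$ and all arcs $\gamma$.
\end{proposition}

\begin{proof}
Suppose not. Then there are arcs $\gamma_i$ over fields $k_i$ of characteristics $p_i\to\infty$ with $\delta(\gamma_i)>i\,h_i$, where $h_i=e(\gamma_i)+\iota(\gamma_i)<\infty$. Choose flags over the rings $V_i$ which witness this.

\emph{Step 1: passage to characteristic zero.} Fix a non-principal ultrafilter. Let $\cO_0\subset\cO$ be the ultraproducts of the rings $k_i[[s]]\subset V_i$. These are valuation rings, and
\[
\mathfrak n=\{(x_i)\in\cO:\ \ord(x_i)/h_i\to\infty\text{ along the ultrafilter}\}
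\]
is a prime ideal. Let $K_0\subset K$ be the fraction fields of $\cO_0/(\mathfrak n\cap\cO_0)\subset\cO/\mathfrak n$. They contain $L$. The derivation $\partial=s\,d/ds$ does not decrease orders, so it acts on $K_0$.

The arcs define a point $t\in\oT(K_0)$. It lies outside $\Theta$ because $e(\gamma_i)\le h_i$, and $\partial t\ne0$ because $\iota(\gamma_i)\le h_i$.

We apply $\Phi$ componentwise to flags over $\cO$, and we compute all distances over $K$. The witnesses define a flag $E$ over $\cO$ with
\begin{equation}\label{eq:wit}
\dist(E,\Phi E)\le\ell(w).
\end{equation}
A pair of flags over $\cO$ lies in $\oO_v$ over $K$ exactly when its components lie in $\oO_v$ modulo $s^{a_i}$ for some $a_i$ with $a_i/h_i\to\infty$. So ($\Phi$1) gives
\begin{equation}\label{eq:contract}
\dist(\Phi E',\Phi E)\le\dist(E',E)
\end{equation}
for every flag $E'$ over $\cO$ refining $\Fil$. If $E'$ is defined over $\cO_0$, then the components of $\Phi E'$ are horizontal by ($\Phi$2). After clearing the denominators of $\nabla$ by a fixed power of an equation of $\Theta$, this is a polynomial identity in a basis and its derivative. Hence $\Phi E'$ is horizontal over $(K_0,\partial)$.

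\emph{Step 2: a horizontal flag close to $\Fil$.} Start with any flag $E_0$ over $\cO_0$ refining $\Fil$. Given $E_j$, put $U_j=\Phi E_j$. The flag $\pr(U_j)$ of Lemma \ref{lem:gate} is defined over $K_0$. Extend it to $\cO_0/(\mathfrak n\cap\cO_0)$ by properness, and lift it to a flag $E_{j+1}$ over $\cO_0$ refining $\Fil$. (This imitates the construction of the canonical filtration in \cite{MW04}.)

Put $d_j=\dist(E_j,E)$. By Lemma \ref{lem:gate}, \eqref{eq:contract} and \eqref{eq:wit},
\[
\dist(U_j,E_{j+1})+d_{j+1}=\dist(U_j,E)\le\dist(U_j,\Phi E)+\dist(\Phi E,E)\le d_j+\ell(w).
\]
The $d_j$ are non-negative integers, so $d_{j+1}\ge d_j$ for some $j$. For this $j$ we get $\dist(U_j,\pr(U_j))\le\ell(w)$. Thus $U_j$ is a horizontal flag over $K_0$, and the $U_j$-orbit of $t^*\Fil$ has dimension at most $\dim\cD-n$. This contradicts Proposition \ref{prop:atyp}.
\end{proof}

\begin{corollary}\label{cor:finite}
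For large $p$, only finitely many points of $\oT_k\smallsetminus\Theta$ have a type of codimension at least $n$.
\end{corollary}

\begin{proof}
Otherwise one such type is constant on a curve. A smooth point of this curve gives an arc with $e=0$ and $\iota=1$. By Proposition \ref{prop:pwz}, its geometric generic point has a flag with $(E,\Phi E)\in\oO_w$ for some $w$ with $\ell(w)\le\dim\cD-n$. This flag extends over $V$, so $\delta=\infty$, contrary to Proposition \ref{prop:diff}.
\end{proof}

\subsection{Removing Wild Ramification}

We have no control over $\iota$ for the arcs which occur in \S\ref{sec:excess}. We will know instead that $e$ is bounded by a fixed power of $p$, and this is enough.

\begin{proposition}\label{prop:loj}
For each $j\ge0$ there is an integer $C_j\ge1$ such that, for all large $p$, every arc with $1\le e(\gamma)<p^j$ satisfies $\delta(\gamma)\le C_j\,e(\gamma)$.
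\end{proposition}

\begin{proof}
The case $j=0$ is vacuous; take $C_0=1$. For $j\ge1$ put $C_j=c_0(1+C_{j-1})$, and write $e=e(\gamma)$. If $\iota(\gamma)\le C_{j-1}e$, we conclude by Proposition \ref{prop:diff}.

Otherwise let $a=C_{j-1}e+1$. Only exponents divisible by $p$ occur in $\gamma$ below order $a$, so $\gamma(s)\equiv\gamma_1(s^p)\bmod s^a$ for some $\gamma_1$. Since $a>e$, we have $e=p\,e(\gamma_1)$, and hence $1\le e(\gamma_1)<p^{j-1}$. By induction,
\[
\delta(\gamma_1(s^p))=p\,\delta(\gamma_1)\le C_{j-1}e<a .
\]
Now \eqref{eq:cong} gives $\delta(\gamma)\le C_{j-1}e$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first prove the following statement in Setup \ref{setup}. Note that $\Theta$ can be chosen to contain any given proper closed subset of $\oT_L$.

\begin{theorem}\label{thm:closed}
For large $p$ and every admissible type $\tau$ of codimension $n$, some point of $\oT_k\smallsetminus\Theta$ has type in the closure of $\tau$.
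\end{theorem}

\subsection{The Main Term}

Let $Y\to\oT$ be the bundle of flags $E$ refining $\Fil$. Let $\cF\to Y$ be the bundle of arbitrary flags $E'$ in $\oH$, and let $\Delta\subset\cF$ be the section $E'=E$. These schemes are smooth and projective over $R$. We again write $\Theta$ for the pullbacks of $\Theta$, which are nef.

Let $w$ be attached to $\tau$ by Proposition \ref{prop:pwz}. Then
\[
m:=\dim Y_k=n+b-\dim\cD=b-\ell(w).
\]
Over $k$ define
\[
\Omega=\{(E,E')\in\cF_k:\ (E',\Phi E)\in\oO_w\}.
\]
This is a bundle of Schubert varieties over $Y_k$, so it is integral of dimension $m+\ell(w)=b$. The section $\Delta$ has codimension $b$. By Proposition \ref{prop:pwz}(b), it suffices to show that $\Delta\cap\Omega\not\subset\Theta$, either for $w$ or for $w'$.

The $G$-equivariant class of $\oO_w$ is a homogeneous polynomial $P_w(x,y)$ of degree $m$ in the Chern roots $x,y$ of the two flags. Its coefficients are rational and independent of $p$, and $P_w(0,y)$ is the class of $\overline{BwB}/B$ in $\cB$. We choose the polynomials compatibly with $w\mapsto w'$.

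On $\cF$ let $x$ and $y$ be the Chern roots of $E'$ and $E$. Since $\Phi E$ is a Frobenius pullback, its Chern roots are $p\,\theta y$, where $\theta$ is one of finitely many signed permutations. Therefore $[\Omega]=P_w(x,p\,\theta y)$. Put
\[
\kappa_w=\int_YP_w(0,\theta y).
\]

\begin{lemma}\label{lem:kappa}
We have $\kappa_w+\kappa_{w'}>0$.
\end{lemma}

\begin{proof}
View $\cD$ as the variety of increasing filtrations $C$. Then $\cB\to\cD$ is the bundle of flags in $\gr^C$, and $Y\to\oT$ is the bundle of flags in $\gr_{\Fil}\oH$. So integration along the fibres is given in both cases by the same operator on polynomials.

Apply this operator to $P_w(0,y)+P_{w'}(0,y)$. The result does not depend on the orientation, so it is a polynomial $Q$ of degree $n$ in the Chern classes of the graded pieces. It satisfies
\[
\kappa_w+\kappa_{w'}=\int_{\oT}Q(\gr_{\Fil}\oH),\qquad Q(\gr^C)=[Z]\ \text{ on }\cD .
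\]
Here $Z$ is a sum of two Schubert varieties, by Proposition \ref{prop:pwz}(a). On $\cD$ the bundle $\gr_i^C=\gr^{r-i}_{\Fil}$ is dual to $\gr^i_{\Fil}$. Hence $(-1)^nQ(\gr_{\Fil})=[Z]$, and Proposition \ref{prop:pos} applies.
\end{proof}

Exchanging $w$ and $w'$ if necessary, we may assume $\kappa_w>0$. There are only finitely many possible values of $\kappa_w$. Intersection numbers of line bundles defined over $R$ do not depend on $k$, so
\begin{equation}\label{eq:main}
\Delta\cdot\Omega=\kappa_w\,p^m+O(p^{m-1}).
\end{equation}
On the other hand, $P_w(0,\theta y)\cdot\Theta$ is pulled back from $Y$ and has degree $m+1$, so it vanishes. Thus for any line bundle $A$ on $\cF$,
\begin{equation}\label{eq:small}
\Omega\cdot\Theta\cdot A^{b-1}=O(p^{m-1}).
\end{equation}

\subsection{The Excess Intersection}\label{sec:excess}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Suppose that $\Delta\cap\Omega\subset\Theta$ as sets. We show that $\Delta\cdot\Omega=O(p^{m-1})$, which contradicts \eqref{eq:main} for large $p$.

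Let $\mathcal J$ be the ideal of $\Delta$, and let $\mathcal N$ be the relative tangent bundle of $\cF\to Y$. It is filtered by line bundles and restricts to the normal bundle of $\Delta$. Fix an ample $A$ on $\cF$, over $R$, such that $\mathcal J\otimes A$ is globally generated and $A\pm z$ is ample for each Chern root $z$ of $\mathcal N$.

Let $\Omega'\to\Omega$ be the normalized blow-up along $\mathcal J$, with exceptional divisor $\Xi$. On $\Omega'$ the class $A'=A-\Xi$ is nef, and $A+A'$ is ample. Since $A-A'$ is effective and $\Theta,A,A'$ are nef, \eqref{eq:small} gives
\begin{equation}\label{eq:mixed}
0\le\Theta\cdot(A')^i\cdot A^{b-1-i}\le\Theta\cdot A^{b-1}=O(p^{m-1})\qquad(0\le i\le b-1).
\end{equation}

We claim that $\Xi\le C_m\Theta$ as divisors on $\Omega'$. Let $\Xi_0$ be a component of $\Xi$, with multiplicity $a$ in $\Xi$ and $e$ in $\Theta$. By assumption $e\ge1$. By \eqref{eq:mixed}, for large $p$,
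\[
e\le e\,\Xi_0\cdot(A+A')^{b-1}\le\Theta\cdot(A+A')^{b-1}<p^m .
\]
Take a formal curve transversal to $\Xi_0$ at a general point. It gives an arc $\gamma$ with $e(\gamma)=e$, together with flags $E,E'$ over $k[[s]]$ such that $(E',\Phi E)\in\oO_w$ and $E\equiv E'\bmod s^a$. Hence $\delta(\gamma)\ge a$. Proposition \ref{prop:loj} gives $a\le C_me$, which proves the claim.

Combining the claim with \eqref{eq:mixed}, we obtain
\begin{equation}\label{eq:segre}
0\le\Xi\cdot(A')^i\cdot A^{b-1-i}=O(p^{m-1}).
\end{equation}
The intersection product is computed by the Segre class of $\Delta\cap\Omega$ in $\Omega$ \cite[Prop.~6.1 and \S4.2]{Ful98}:
\[
\Delta\cdot\Omega=\sum_{j=1}^b(-1)^{j-1}c_{b-j}(\mathcal N)\cdot\Xi^j=\sum_{j=1}^b\Xi\cdot(A'-A)^{j-1}\cdot c_{b-j}(\mathcal N).
\]
Write each Chern root as $z=\frac12\big((A+z)-(A-z)\big)$ and expand. We get a bounded number of terms, each a bounded multiple of the product of $\Xi$ with $b-1$ nef classes. In such a product, replacing $A\pm z$ by $2A$ can only increase the value. So every term is $O(p^{m-1})$ by \eqref{eq:segre}.
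\end{proof}

\subsection{From Closed Strata to Open Strata}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $T$ is quasi-projective. For $1\le j\le n$, a general linear section $T_j\subset T$ of dimension $j$ is smooth and geometrically connected. Its period map is generically finite, and it has the same monodromy as $T$ by the Lefschetz theorem. So Lemma \ref{lem:extend} applies to it.

By Corollary \ref{cor:finite}, after removing from $T$ a proper closed subset of $T_j$ which is independent of $p$, we have:
\begin{itemize}
\item[$(*)_j$] for large $p$, only finitely many points of $T_{j,k}$ have a type of codimension at least $j$.
\end{itemize}
If $c=0$, the theorem follows from $(*)_1$, as there is only one admissible type of codimension zero.

Let $c\ge1$. If $c<n$, first choose $T_{c+1}$ and arrange $(*)_{c+1}$, and then choose $T_c$ inside it. In either case arrange $(*)_c$. Theorem \ref{thm:closed}, with $\Theta$ large enough, gives a point $t\in T_c(k)$ with type in the closure of $\tau$. This proves (a).

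For (b), let $S_\tau\subset T_k$ be the locus where the type lies in the closure of $\tau$. It is the preimage of a closed substack of codimension $c$ in a smooth stack, so its components have codimension at most $c$. By $(*)_c$, those through $t$ have codimension exactly $c$. Every other type in the closure of $\tau$ has codimension at least $c+1$. By $(*)_{c+1}$, the locus of these types has codimension at least $c+1$ at $t$. So each component of $S_\tau$ through $t$ has generic type $\tau$.
\end{proof}

\section{Hypersurfaces}

\subsection{Types}

\begin{proof}[Proof of Theorem \ref{thm:types}]
The universal family of smooth hypersurfaces has big monodromy \cite{Bea86}. Its period map has rank $n(r,d)$ by the local Torelli theorem \cite{Gri69}. Apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Newton Polygons}

Let $\nu$ be as in Theorem \ref{thm:newton}. We construct a type which forces the Newton polygon to be $\nu$, and we bound its codimension. The construction is that of Oort's minimal $p$-divisible groups \cite{Oor05}, and Lemma \ref{lem:force} is in the spirit of \cite{Oor05,Vie14}. We give direct proofs.

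For a slope $\lambda$ with denominator $q$, let $M_\lambda$ be the $F$-crystal over $k$ with basis $e_x$, for $x\in\frac1q\IZ\cap[0,1)$, and
\[
Fe_x=p^{\lfloor x+\lambda\rfloor}e_{\{x+\lambda\}} .
\]
Let $M_\nu$ be the direct sum of such crystals with Newton polygon $\nu$.

Recall that an $F$-crystal $M$ defines an $F$-zip on $M/pM$. With $M^i=F^{-1}(p^iM)$, the steps $\Fil^i$ and $C_i$ are the images of $M^i$ and $p^{-i}FM^i$, and $\varphi_i$ is induced by $p^{-i}F$. For a smooth hypersurface with $p\nmid d$, this recovers the $F$-zip on primitive de Rham cohomology \cite[Thm.~8.26]{BO78}. We enlarge $p_0$ so that $p_0\ge d$.

\begin{lemma}\label{lem:adm}
The $F$-zip $M_\nu/p$ underlies an admissible type $\tau_\nu$.
\end{lemma}

\begin{proof}
The Hodge slopes of $M_\lambda$ lie in $\{\lfloor\lambda\rfloor,\lceil\lambda\rceil\}$ and have average $\lambda$. So for every integer $i$, the Hodge polygon of $M_\nu$ has the same supporting line of slope $i$ as $\nu$. To see that this polygon is $\mu$, it suffices to show that $\nu$ and $\mu$ have the same supporting line of slope $i$.

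If they do not, then $i$ lies strictly between the extreme slopes of $\mu$. Since the vertices are integral, $\nu-\mu\ge1$ along the edge of $\mu$ of slope $i$. So $a(\nu)$ is at least the length of that edge. By \cite{Gri69}, this length is $\dim\mathcal R_s$, where $\mathcal R$ is the Jacobian ring and $s=(i+1)d-r-2$. The neighbouring Hodge numbers are non-zero, so $d\le s\le(r+2)(d-2)-d$. The Hilbert function of $\mathcal R$ is symmetric and unimodal on $[0,(r+2)(d-2)]$. Hence $a(\nu)\ge\dim\mathcal R_d=n(r,d)$, contrary to our hypothesis.

For the polarization, pair $M_\lambda$ with its twisted dual $M_{r-\lambda}$ when $\lambda\ne r/2$. If $r$ is odd, $M_{r/2}$ has rank two and carries a compatible perfect alternating form. If $r$ is even, $M_{r/2}$ has rank one, and we may give $\langle e_0,e_0\rangle$ any value in $\IZ_p^\times$. Multiplying this value by a non-square in one summand changes the sign of the type, so we can match the sign of the family.
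\end{proof}

\begin{lemma}\label{lem:codim}
The type $\tau_\nu$ has codimension at most $a(\nu)$.
\end{lemma}

\begin{proof}
The stack has dimension zero, so the codimension of a type is the dimension of its automorphism group. By the Cayley transform $g\mapsto(1-g)(1+g)^{-1}$, this is at most the dimension of the group of skew-adjoint endomorphisms of the $F$-zip. These are the $\varphi_0$-fixed elements of $\Fil^0\cap C_0$ in the adjoint $F$-zip $\mathfrak g$, which is a twist of $\mathrm{Sym}^2$ or $\bigwedge^2$ of $M_\nu/p$.

The monomial basis of the adjoint crystal splits into cycles $f_1,\dots,f_l$ with $Ff_j=\pm p^{a_j}f_{j+1}$. On one cycle, the conditions on $\sum u_jf_j$ are
\[
u_j=0\ \text{ if }a_j<0,\qquad u_{j+1}=0\ \text{ if }a_j>0,\qquad u_{j+1}=\pm u_j^p\ \text{ if }a_j=0 .
\]
There is one free parameter for each negative $a_j$ whose next non-zero term is positive. The number of these is at most $\frac12\big(\sum|a_j|-|\sum a_j|\big)$.

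Summing over the cycles gives the bound
\[
\tfrac12\sum_\alpha\big(|\langle\alpha,\mu\rangle|-|\langle\alpha,\nu\rangle|\big)=\langle2\rho,\mu-\nu\rangle ,
\]
where $\alpha$ runs over the roots of $G$, $2\rho$ is the sum of the positive roots, and $\mu,\nu$ are read as dominant coweights. Put $g_j=\nu(j)-\mu(j)$. In the symplectic case the bound equals $2\sum_{j\le h/2}g_j=a(\nu)$. In the orthogonal case it is at most $2\sum_{j<h/2}g_j\le a(\nu)$.
\end{proof}

\begin{lemma}\label{lem:force}
An $F$-crystal $(M,F')$ whose $F$-zip is isomorphic to $M_\nu/p$ has Newton polygon $\nu$.
\end{lemma}

\begin{proof}
Index the standard basis of $M_\nu$ so that $Fe_i=p^{a_i}e_{\pi(i)}$, and let $x_i\in[0,1)$ be the label of $e_i$. Lift the corresponding basis of $M/p$ to elements $e_i\in M^{a_i}$. Modulo $p$, the vector $p^{-a_i}F'e_i$ equals $e_{\pi(i)}$ plus a combination of the $e_{\pi(j)}$ with $a_j<a_i$. Proceeding by increasing $a_i$, we remove this combination by subtracting multiples of $p^{a_i-a_j}e_j$ from $e_i$. In the resulting basis $F'=gF$ with $g\equiv1\bmod p$.

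Define a valuation on $M$ by $v(\sum u_ie_i)=\min(v_p(u_i)+x_i)$, and give $\bigwedge^jM$ the induced valuation. Then $g-1$ strictly increases $v$ on $\bigwedge^jM$. The operator $F$ increases the valuation of a monomial by exactly the sum of the slopes of its factors. This sum is at least $\nu(j)$, with equality for some monomial $e$. So for all $q\ge1$ and all $y\in\bigwedge^jM$,
\[
v(F'^{\,q}y)\ge v(y)+q\,\nu(j),\qquad v(F'^{\,q}e)=v(F^qe)=v(e)+q\,\nu(j).
\]
Hence the least slope of $\bigwedge^jF'$ is $\nu(j)$ for every $j$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:newton}]
By Lemmas \ref{lem:adm} and \ref{lem:codim}, the type $\tau_\nu$ is admissible of codimension less than $n(r,d)$. Theorem \ref{thm:types} provides a smooth hypersurface of this type. Its Newton polygon is $\nu$ by Lemma \ref{lem:force}.
\end{proof}

\end{document}
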